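\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\form}{\langle\cdot,\cdot\rangle}
\newenvironment{stm}[2]{\label{#2}{\bf #1.\ }\em}{\par}

\begin{document}
\title{On the Schmid--Vilonen conjecture for complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Schmid and Vilonen on the signs of invariant Hermitian forms is proved
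for Harish-Chandra modules over complex reductive groups and for highest weight modules.
The proof also gives an algebraic description of the Hodge filtration of these modules.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns invariant Hermitian forms on irreducible modules which need not be unitary.
Let $G$ be a connected complex reductive group with Lie algebra $\fg$ and flag variety $X$, and let
$U\subset G$ be a compact real form with Lie algebra $\fu$. Let $\lambda$ be a real dominant weight, that is,
$\langle\lambda,\alpha^\vee\rangle\geq0$ for all positive roots $\alpha$; it may be singular or non-integral.
We denote by $\cD_\lambda$ the corresponding sheaf of twisted differential operators on $X$, with $\cD_\rho=\cD_X$.

Let $K\subset G$ be either the complexified maximal compact subgroup $G_{\mathbb R}\cap U$ of a real form $G_{\mathbb R}$,
or a maximal unipotent subgroup $N$. Take an irreducible $K$-equivariant $\cD_\lambda$-module $\cM$ with
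$V:=\Gamma(X,\cM)\neq0$. By~\cite{BB}, one obtains in this way all irreducible Harish-Chandra modules
(resp., highest weight modules) with real infinitesimal character.

Schmid and Vilonen~\cite{SV1} observed that $\cM$ underlies a polarized complex Hodge module.
We index its Hodge filtration so that $F_{-1}\cM=0\neq F_0\cM$, and set $F_pV:=\Gamma(X,F_p\cM)$.
The integral of the polarization over $X$ is a $\fu$-invariant Hermitian form $\form$ on $V$, which is positive definite on $F_0V$.
Call a Hermitian form on a filtered space $V$ {\em polarized} if for every $p$ it is non-degenerate on $F_pV$ and
\begin{equation}\label{SV}
(-1)^p\langle v,v\rangle>0\quad\text{ for all non-zero }\ v\in F_pV\cap(F_{p-1}V)^\perp .
\end{equation}
The main conjecture of~\cite{SV1} asserts that the form $\form$ is polarized. In other words, the Hodge--Riemann relations
should hold on the infinite-dimensional space $V$.

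The earlier results known to us are as follows:
\begin{itemize}
\item the conjecture holds for $SL(2,\mathbb R)$~\cite{SV2} and for tempered modules~\cite{DV2}
(we also recall, without a reference at hand, that antidominant Verma modules have been treated);
\item the lowest $K$-types of a Harish-Chandra module lie in $F_0V$~\cite{DV1};
\item the signature of each $K$-isotypic component of a Harish-Chandra module is the one predicted by~(\ref{SV})~\cite{DV3}.
\end{itemize}
The last result, due to Davis and Vilonen, is the closest to ours. It yields the unitarity criterion proposed in~\cite{SV1},
and with it the conjecture for unitary modules. Signatures were computed earlier in~\cite{Y} and~\cite{ALTV}.
However, the signature of an isotypic component does not show that the form is non-degenerate on $F_pV$, and it does not determine the
individual signs in~(\ref{SV}).

We prove the conjecture in two cases, with no restriction on the rank, on $\lambda$, or on the module.

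\subsection{}
\begin{stm}{Theorem}{thmA}
The Schmid--Vilonen conjecture holds
\begin{enumerate}
\item[(i)] for every irreducible highest weight module with real highest weight;
\item[(ii)] for every irreducible Harish-Chandra module with real infinitesimal character over a connected complex reductive group,
viewed as a real group.
\end{enumerate}
\end{stm}

The first part of the paper (Sections~\ref{secB} and~\ref{secC}) is algebraic. There $\fg=\fn^-\oplus\fh\oplus\fn$ is any
symmetrizable Kac--Moody algebra. We set
$$q(\mu):=\tfrac12\|\mu+\rho\|^2 .$$
An increasing filtration of a module in the category $\cO$ by $\fh$-stable subspaces is called {\em admissible} if it is finite
on each weight space and
$$\fn F_p\subset F_p,\qquad \fn^-F_p\subset F_{p+1}.$$

\subsection{}
\begin{stm}{Theorem}{thmB}
Let $L$ be the irreducible module with real highest weight $\Lambda$, with its Hermitian Shapovalov form.
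Among the admissible filtrations of $L$ for which the highest weight vector lies in $F_0\setminus F_{-1}$,
exactly one makes the form polarized. It is the only one of them which satisfies
\begin{align}
F_pL_\mu&=\{v\in L_\mu\mid \fn v\subset F_pL\} &&\text{if }\ q(\mu)<q(\Lambda),\label{max}\\
F_pL_\mu&=(\fn^-F_{p-1}L)_\mu &&\text{if }\ q(\mu)>q(\Lambda).\label{min}
\end{align}
If $q(\mu)=q(\Lambda)$ and $\mu\neq\Lambda$, then both equalities hold for this filtration.
\end{stm}

\subsection{}
\begin{stm}{Theorem}{thmC}
Let $M$ be a module in $\cO$ with real weights, an admissible filtration and a polarized invariant Hermitian form.
Let $\mu$ be such that $q(\nu)>q(\mu)$ for all weights $\nu>\mu$ of $M$.
Then the form is polarized on the space $M_\mu^{\fn}$ of singular vectors of weight $\mu$, for the induced filtration.
\end{stm}

In the second part (Sections~\ref{secO} and~\ref{secHC}) we show that the Hodge filtration of a highest weight module
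satisfies~(\ref{max}) and~(\ref{min}), and we deduce Theorem~\ref{thmA}. This has the following consequence.

\subsection{}
\begin{stm}{Corollary}{corD}
The Hodge filtration of the modules in Theorem~\ref{thmA}~(i) is given by the recursion of Theorem~\ref{thmB}.
The Hodge filtration of the modules in~(ii) is then given by formula~(\ref{types}) below.
\end{stm}

\subsection{}
A related use of the Casimir operator appears in the work of Gorelik and Kac on vacuum modules~\cite{GK}. They filter a module by submodules over a subalgebra,
and control it through the sign of $\|\Lambda+\rho\|^2-\|\mu+\rho\|^2$ on the primitive weights $\mu$ of the layers.
They also use the Jantzen deformation of the invariant form. The same sign appears here for the Hodge filtration and the Borel subalgebra
(Proposition~\ref{vanish}), and we deform the form in a pencil built from the Casimir operator (Section~\ref{secC}).

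Several ideas are borrowed. Induction on weights by means of the Casimir operator is the standard proof of unitarity of
integrable modules~\cite{K}, Theorem~11.7. Deducing non-degeneracy from lower cases of the Hodge--Riemann relations, and then signs
from continuity, is the pattern of~\cite{dCM} and~\cite{EW}. The relations~(\ref{kahler}) are of the Kodaira--Nakano type;
compare~\cite{T} and~\cite{BG}. The wall crossing of Hodge filtrations in Section~\ref{secO} follows~\cite{DV3}.

\subsection{}
We do not settle the conjecture for real forms other than complex groups. The step which is special to complex groups is
formula~(\ref{types}), which realizes the $K$-multiplicity spaces as spaces of singular vectors in the category $\cO$.

\section{Preliminaries}

\subsection{Polarized forms}\label{pol}
Let $Y$ be a finite-dimensional space with a finite increasing filtration. If a Hermitian form is non-degenerate on every $F_p$, then
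$$Y=\bigoplus_pY_p,\quad F_p=\bigoplus_{i\leq p}Y_i,\quad F_p^\perp=\bigoplus_{i>p}Y_i,\quad
\text{where }\ Y_p:=F_p\cap F_{p-1}^\perp .$$
Such a form is polarized if and only if its signature on each $F_p$ equals $\sum_{i\leq p}(-1)^i\dim F_i/F_{i-1}$.
This gives the {\em continuity principle}: in a connected continuous family of forms which are non-degenerate on every $F_p$,
either all members are polarized or none is.

An orthogonal direct sum of filtered spaces is polarized if and only if the summands are.
If $Y$ is polarized and $E$ is positive definite, then $Y\otimes E$ is polarized for the filtration $F_p\otimes E$.

\subsubsection{}
\begin{stm}{Lemma}{limit}
Let $h,k$ be Hermitian forms on $Y$, and let $R$ be the radical of $k$. Assume that $k+sh$ is polarized for all small $s>0$.
Assume also that, for every $p$, the radical of $k|_{F_p}$ is $R\cap F_p$ and $h$ is non-degenerate on $R\cap F_p$.
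Then $h$ is polarized on $R$.
\end{stm}
\begin{proof}
Choose a complement $R'$ to $R$ such that $F_p=(R\cap F_p)\oplus(R'\cap F_p)$ for all $p$.
The operator equal to $s^{-1/2}$ on $R$ and to $1$ on $R'$ preserves the filtration, so the pullback of $k+sh$ by it is polarized.
As $s\to0$, this pullback tends to the orthogonal sum $h|_R\oplus k|_{R'}$, which is non-degenerate on every $F_p$.
By the continuity principle this sum is polarized.
\end{proof}

\subsection{Notation}
For Kac--Moody algebras we follow~\cite{K}. Let $x\mapsto x^*$ be the antilinear anti-involution of $\fg$ which fixes
$\fh_{\mathbb R}$ and exchanges the Chevalley generators. A Hermitian form on a module is {\em invariant} if
$\langle xv,w\rangle=\langle v,x^*w\rangle$; for finite-dimensional $\fg$ this is $\fu$-invariance.
Distinct real weight spaces are orthogonal, so a module is polarized if and only if all its weight spaces are.
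The Shapovalov form is normalized to be positive on the highest weight vector.

The form $(x,y^*)$ is positive definite on $\fn$. We choose an orthonormal basis $\{e_i\}$ of $\fn$ consisting of root vectors,
with roots $\alpha_i$, and set $f_i:=e_i^*$. The Casimir operator of a module $M$ in $\cO$ is normalized by
\begin{equation}\label{cas}
\Omega=q(\mu)+\sum_if_ie_i\quad\text{ on }M_\mu .
\end{equation}
It is self-adjoint and commutes with $\fg$. For an admissible filtration one has
\begin{equation}\label{adm}
\fn F_p^\perp\subset F_{p-1}^\perp,\qquad \Omega F_p\subset F_{p+1}.
\end{equation}

\subsubsection{}\label{grform}
For an admissible filtration, $\gr M$ is a module over $\fb=\fh\oplus\fn$, which acts in degree $0$, and over the symmetric algebra
$S(\fn^-)$, where $\fn^-$ acts in degree $1$. Since the filtration is finite on weight spaces,
\begin{itemize}
\item the equality in~(\ref{max}) holds for all $p$ if and only if $(\gr L)_\mu^{\fn}=0$;
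\item the equality in~(\ref{min}) holds for all $p$ if and only if $(\gr L/\fn^-\gr L)_\mu=0$.
\end{itemize}

\section{Proof of Theorem~\ref{thmB}}\label{secB}

We argue by induction on the height of $\Lambda-\mu$. The induction step is Lemma~\ref{step}.

\subsection{The Laplacian}
Fix $\mu\neq\Lambda$ and set $c:=q(\Lambda)-q(\mu)$. Let
$$C^j:=\Bigl({\bigwedge}^j\fn^*\otimes L\Bigr)_\mu$$
be the part of weight $\mu$ of the standard cochain complex, where $\fn^*$ is the restricted dual.
These spaces are finite-dimensional. One has $C^0=L_\mu$, and $C^j$ with $j>0$ involves only the spaces $L_\nu$ with $\nu>\mu$.

Declare the monomials in the dual basis $\{\epsilon^i\}$ to be orthonormal. Then $C^j$ inherits a non-degenerate form and a filtration from $L$.
The differential and its adjoint are
$$d=\sum_i\epsilon^i\otimes e_i+d_{\fn}\otimes1,\qquad d^*=\sum_i\iota_i\otimes f_i+d_{\fn}^*\otimes1,$$
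where $d_{\fn}$ is the differential with trivial coefficients and $\iota_i$ is contraction with $e_i$.
Kostant's formula (\cite{Ko}; for Kac--Moody algebras see~\cite{Ku}, Section~3.4) states that
\begin{equation}\label{kostant}
dd^*+d^*d=c .
\end{equation}
It is usually stated for dominant integral $\Lambda$. For fixed $\Lambda-\mu$ both sides act on the complex of the Verma module
by operators polynomial in $\Lambda$, and this complex equals $C^\bullet$ for all sufficiently dominant integral $\Lambda$.
Hence~(\ref{kostant}) holds for all Verma modules and their quotients.

For an admissible filtration one has $dF_p\subset F_p$ and $dF_p^\perp\subset F_{p-1}^\perp$.
Since $L$ is irreducible, $d$ is injective on $C^0$.

\subsection{}
\begin{stm}{Lemma}{step}
Let $F$ be an admissible filtration such that $L_\nu$ is polarized for all $\nu>\mu$.
If $c>0$ (resp., $c<0$), then $L_\mu$ is polarized if and only if the equality in~(\ref{max}) (resp., in~(\ref{min})) holds for all $p$.
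If $c=0$, then $L_\mu$ is polarized and both equalities hold.
\end{stm}
\begin{proof}
By assumption $C^j$ is polarized for $j>0$. Let $v\in C^0$ lie in $F_p\cap F_p^\perp$. Then $dv\in F_p\cap F_{p-1}^\perp$ and
$\langle dv,dv\rangle=c\langle v,v\rangle=0$. Hence $dv=0$, and $v=0$. Thus the form is non-degenerate on every $F_pC^0$, and we have
decompositions $C^j=\bigoplus_pC^j_p$ as in Section~\ref{pol} for all $j\geq0$.

Let $\{\cdot,\cdot\}$ be the orthogonal sum of the forms $(-1)^p\form$ on the spaces $C^j_p$, and let $\dagger$ denote the adjoint for it.
This form is positive definite on $C^j$ for $j>0$ and non-degenerate on $C^0$. We have to decide when it is positive definite on $C^0$.

One has $dC^j_p\subset F_p\cap F_{p-2}^\perp$. Therefore $d=d_0+d_1$, where $d_0$ preserves $p$ and $d_1$ lowers it by one, and
$d^*=d_0^\dagger-d_1^\dagger$. The components of degree $-1$ of $d^2=0$ and of~(\ref{kostant}) are
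\begin{equation}\label{kahler}
d_0d_1+d_1d_0=0,\qquad d_0^\dagger d_1+d_1d_0^\dagger=0 .
\end{equation}
Consider the operators $P_0:=d_0^\dagger d_0$ and $P_1:=d_1^\dagger d_1$ on $C^0$. The component of degree $0$ of~(\ref{kostant}) gives
\begin{equation}\label{PP}
P_0-P_1=c ;
\end{equation}
in particular, they commute. For $v\in C^0$ we obtain from~(\ref{kahler})
\begin{equation}\label{third}
0\leq\{d_0d_1v,d_0d_1v\}=-\{d_0^\dagger d_1d_0v,d_1v\}=\{d_1P_0v,d_1v\}=\{P_0P_1v,v\}.
\end{equation}

Suppose that $c\geq0$ and that $d_0$ is injective on $C^0$. Then
$$[v,w]:=\{P_0v,w\}=\{d_0v,d_0w\}$$
is a positive definite form, and $P_0$ is invertible. For this form $P_1$ is self-adjoint, and it is non-negative by~(\ref{third}).
Hence the invertible operator $P_0=P_1+c$ is positive, and $\{v,v\}=[P_0^{-1}v,v]>0$ for $v\neq0$. So $L_\mu$ is polarized.
Exchanging the indices $0$ and $1$, we get the same conclusion if $c\leq0$ and $d_1$ is injective on $C^0$.

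Conversely, let $L_\mu$ be polarized. By~(\ref{PP}), $d_0$ is injective on $C^0$ if $c>0$, and $d_1$ is injective on $C^0$ if $c<0$.

If $c=0$, then $\{d_0v,d_0v\}=\{d_1v,d_1v\}$. So $d_0$ and $d_1$ have the same kernel in $C^0$. This kernel is killed by $d$, hence is zero.

Finally, $d_0$ is the map $\gr_pC^0\to\gr_pC^1$ induced by $d$, and $-d_1^\dagger$ is the map $\gr_{p-1}C^1\to\gr_pC^0$ induced by $d^*$.
Thus $d_0$ is injective on $C^0$ if and only if $(\gr L)_\mu^{\fn}=0$, and $d_1$ is injective on $C^0$ if and only if
$(\gr L/\fn^-\gr L)_\mu=0$. The lemma now follows from~\ref{grform}.
\end{proof}

\subsection{End of the proof}
By Lemma~\ref{step} and induction, a filtration as in the theorem is polarized if and only if it satisfies~(\ref{max}) and~(\ref{min}).
In that case both equalities hold when $c=0$, so the filtration is determined recursively. This proves uniqueness.

For existence, suppose that $F$ is defined and admissible on the weight spaces $L_\nu$ with $\nu>\mu$.
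Denote the right-hand sides of~(\ref{max}) and~(\ref{min}) by $F_p^{\max}$ and $F_p^{\min}$.
For $u\in F_{p-1}L_{\mu+\alpha_i}$ one has
$$e_jf_iu=f_ie_ju+[e_j,f_i]u\in F_pL,$$
so $F_p^{\min}\subset F_p^{\max}$. Since $L$ is irreducible, $F_p^{\max}=0$ for $p\ll0$ and $F_p^{\min}=L_\mu$ for $p\gg0$.
Hence each of the two filtrations extends $F$ admissibly. We take $F^{\max}$ if $c>0$ and $F^{\min}$ otherwise. \qed

\subsection{Remark: vacuum modules}
Let $\fg$ be the affinization of a simple Lie algebra $\dot\fg$, and let $\Lambda=k\Lambda_0$ with real $k<-h^\vee$.
The PBW filtration of $L$ is admissible and satisfies~(\ref{min}). An $\fn$-invariant vector in $\gr L$ has weight
$\mu=k\Lambda_0-n\delta+\dot\mu$ with $n\geq 0$ and $\dot\mu$ dominant, so
$$2q(\mu)-2q(\Lambda)=-2n(k+h^\vee)+(\dot\mu,\dot\mu+2\dot\rho)\geq0 .$$
Thus~(\ref{max}) holds too, and the PBW filtration is polarized. For every other real $k$, Theorem~\ref{thmB} still provides a polarized filtration.
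Such sign conditions are part of the graded unitarity studied in~\cite{ABLR} and~\cite{BK}. That notion also requires compatibility
with the vertex algebra products, which we do not claim.

\section{Proof of Theorem~\ref{thmC}}\label{secC}

Here $\Omega$ need not be a scalar, and we use it to deform the form. For $a\in\mathbb R$ set
$$h_a(v,w):=\langle(\Omega-a)v,w\rangle .$$
In this section $\perp$ always refers to the original form $\form$.

\subsection{}
\begin{stm}{Lemma}{key}
Assume that $h_a$ is polarized on $M_{\nu+\alpha}$ for all positive roots $\alpha$. Let $u,z\in F_pM_\nu$ be such that $\fn z=0$ and
$$w:=(\Omega-a)u-z\in F_p^\perp .$$
Then $\fn u=0$ and $w=0$.
\end{stm}
\begin{proof}
By~(\ref{adm}), $w\in F_{p+1}\cap F_p^\perp$. Hence $(-1)^p\langle w,w\rangle\leq0$, with equality only for $w=0$.

The vector $e_iu$ lies in $F_p$, and $(\Omega-a)e_iu=e_iw\in F_{p-1}^\perp$. So $e_iu$ is $h_a$-orthogonal to $F_{p-1}$.
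Hence $(-1)^ph_a(e_iu,e_iu)\geq0$, with equality only for $e_iu=0$.

Since $w$ is orthogonal to $u$ and $z$, formula~(\ref{cas}) gives
$$\sum_ih_a(e_iu,e_iu)=\sum_i\langle e_iw,e_iu\rangle=\langle w,(\Omega-q(\nu))u\rangle=\langle w,w\rangle .$$
The two ends have opposite signs, so all the terms vanish.
\end{proof}

\subsection{}
\begin{stm}{Corollary}{pencil}
Let $\mu$ be as in Theorem~\ref{thmC}. The form $h_a$ is polarized on $M_\nu$ if $\nu>\mu$ and $a\leq q(\mu)$,
and also if $\nu=\mu$ and $a<q(\mu)$.
\end{stm}
\begin{proof}
There are finitely many weights $\nu\geq\mu$, and we use descending induction on them. In both cases $a<q(\nu)$.
Let $u$ lie in the radical of $h_a$ on $F_pM_\nu$. Lemma~\ref{key} with $z=0$ gives $\fn u=0$ and
$0=(\Omega-a)u=(q(\nu)-a)u$, so $u=0$. Thus $h_a$ is non-degenerate on every $F_pM_\nu$ for all $a$ in the stated half-line.
As $a\to-\infty$, the form $h_a/|a|$ tends to the polarized form $\form$. It remains to apply the continuity principle.
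\end{proof}

\subsection{End of the proof}
Set $R:=M_\mu^{\fn}$, and let $k$ be the form $h_{q(\mu)}$ on $M_\mu$. By~(\ref{cas}), $R$ lies in the radical of $k$.
By Corollary~\ref{pencil}, Lemma~\ref{key} applies to $\nu=\mu$ and $a=q(\mu)$. With $z=0$ it shows that the radical of
$k|_{F_p}$ is exactly $R\cap F_p$.

Let $z\in R\cap F_p$ be orthogonal to $R\cap F_p$. The functional $\langle z,\cdot\rangle$ on $F_pM_\mu$ vanishes on the radical of
$k|_{F_p}$, so it equals $k(u,\cdot)$ for some $u\in F_pM_\mu$. This means that $(\Omega-q(\mu))u-z\in F_p^\perp$.
By Lemma~\ref{key}, $u\in R$ and $z=(\Omega-q(\mu))u=0$. Hence $\form$ is non-degenerate on $R\cap F_p$.

Finally, $k+s\form=h_{q(\mu)-s}$ is polarized for $s>0$ by Corollary~\ref{pencil}. The theorem follows from Lemma~\ref{limit}. \qed

\section{Proof of Theorem~\ref{thmA} (i)}\label{secO}

From now on $\fg$ is finite-dimensional. The center acts by scalars on the modules considered, so we assume that $G$ is
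semisimple and simply connected. We check~(\ref{max}) and~(\ref{min}) by moving $\lambda$ along the ray $t\lambda$:
towards $t=\infty$ for the first formula and towards $t=0$ for the second.

\subsection{Facts on Hodge modules}\label{facts}
We use Saito's theory~\cite{Sa1}, \cite{Sa2} with complex coefficients~\cite{SS}, in the twisted form of~\cite{SV1} and~\cite{DV1}.
Twisted mixed Hodge modules form an abelian category of finite length, whose morphisms are strict for $F$.
A simple object has an irreducible underlying $\cD_\lambda$-module, which determines $F$ up to a shift.
We also need the following two theorems, valid for real dominant $\lambda$.
\begin{itemize}
\item (Beilinson--Bernstein~\cite{BB}.) The functor $\Gamma$ is exact. It takes an irreducible $\cD_\lambda$-module to zero or to
an irreducible $\fg$-module, and the non-zero modules obtained from non-isomorphic irreducible $\cD_\lambda$-modules are non-isomorphic.
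The operator $\Omega$ acts on global sections by $\frac12\|\lambda\|^2$.
\item (Davis--Vilonen~\cite{DV3}.) If a $\cD_\lambda$-module $\cM$ underlies a twisted mixed Hodge module, then
$H^i(X,F_p\cM)=0$ for all $p$ and all $i>0$.
\end{itemize}
By the second theorem, $\gr\Gamma(\cM)=\Gamma(\gr\cM)$, and this is an exact functor of the mixed Hodge module $\cM$.

\subsection{Notation}
Let $B=HN$ be the Borel subgroup with Lie algebra $\fb$, and write $X=G/B^-$. The line bundle $\cO(\nu)$ has fibre of weight $w\nu$
at the point $x_w:=wB^-$. Fix $w$ in the Weyl group, and let $j:X_w=Nx_w\to X$ be the inclusion of the Schubert cell. Set
$$\Phi:=\{\alpha>0\mid w^{-1}\alpha<0\}.$$
The stabilizer $\fn_w\subset\fn$ of $x_w$ has the set of roots $\Phi$. The fibre at $x_w$ of the normal bundle $\cN$ of $X_w$ has the set of
weights $-\Phi$, whose sum is $w\rho-\rho$. Note that
\begin{equation}\label{Phi}
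(w\lambda,\alpha)\leq0\quad\text{ for }\alpha\in\Phi\text{ and dominant }\lambda .
\end{equation}

For integral $\nu$ let $\sigma^\nu$ be the nowhere vanishing $N$-invariant section of $\cO(\nu)$ over $X_w$, normalized
multiplicatively in $\nu$. Taking formal real powers, we obtain the twisted local system $\cE_\lambda=\cO_{X_w}\sigma^{\lambda-\rho}$.
We place it in Hodge degree $0$. There are morphisms of mixed Hodge modules
$$j_!\cE_\lambda\twoheadrightarrow\cL_w(\lambda)\hookrightarrow j_*\cE_\lambda ,$$
and the $\cL_w(\lambda)$ are all the irreducible $N$-equivariant $\cD_\lambda$-modules. Up to shifts of $F$, the other simple subquotients
of $j_!\cE_\lambda$ and $j_*\cE_\lambda$ are of the form $\cL_y(\lambda)$ with $\dim X_y<\dim X_w$.

Let $B$ act on $\cE_\lambda$ so that it fixes $\sigma^{\lambda-\rho}$. Then $B$ acts on the three modules above and preserves their filtrations.
The action of $\fb\subset\Gamma(\cD_\lambda)$ is the differential of this action plus the character $w(\lambda-\rho)$.
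In particular, their global sections lie in $\cO$ and have admissible Hodge filtrations.

\subsection{Dependence on $\lambda$}
Let $\pi:Z\to\overline{X_w}\subset X$ be a Bott--Samelson resolution. It is $B$-equivariant, and $Z\setminus X_w$ is a divisor
$D=D_1+\dots+D_l$ with simple normal crossings. Let $m_i(\nu)$ be the order of $\sigma^\nu$ along $D_i$, extended linearly to real weights.
For regular dominant integral $\nu$, the section $\sigma^\nu$ extends to $\overline{X_w}$ and vanishes on its boundary.
Hence $m_i$ is positive on regular dominant weights and non-negative on dominant ones.

Define $r^*(\lambda),r^!(\lambda)\in\mathbb Z^l$ by
$$r^*_i(\lambda):=\lfloor m_i(\lambda-\rho)\rfloor+1,\qquad r^!_i(\lambda):=\lceil m_i(\lambda-\rho)\rceil .$$
Consider the Koszul complex
$$\cK:=\omega_{Z/X}\otimes{\bigwedge}^{-\bullet}T_Z(-\log D)\otimes\pi^*S(T_X)$$
of the map $T_Z(-\log D)\to\pi^*T_X$. For $r\in\mathbb Z^l$ set
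$$\Gamma_r:=\mathbb H^0\bigl(Z,\cK\otimes\cO({\textstyle\sum}r_iD_i)\bigr).$$
This is a module over $B$ and over $S(\fg)$, and its definition does not involve $\lambda$.
The next lemma is an explicit case of the semi-continuity of Hodge filtrations in~\cite{DV3}.

\subsubsection{}
\begin{stm}{Lemma}{semi}
For dominant $\lambda$ there are isomorphisms of $B$-modules and of $S(\fg)$-modules
$$\gr\Gamma(j_*\cE_\lambda)\cong\Gamma_{r^*(\lambda)},\qquad \gr\Gamma(j_!\cE_\lambda)\cong\Gamma_{r^!(\lambda)} .$$
Moreover, $F_0\Gamma(j_*\cE_\lambda)\neq0$.
\end{stm}
\begin{proof}
Trivialize the twist locally on $Z$, and let $z_i$ be a local equation of $D_i$. Then $\sigma^{\lambda-\rho}$ becomes
$\prod z_i^{m_i(\lambda-\rho)}$. We use the standard description of the two extensions across a normal crossing divisor
(\cite{Sa2}, Section~3; \cite{SS}). The $*$-extension (resp., the $!$-extension) of $\cE_\lambda$ to $Z$ is
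$\cD_Z\otimes_{\cD_Z(\log D)}\cE'$, filtered by the order of differential operators. Here $\cE'$ is the Deligne lattice with exponents
in $[-1,0)$ (resp., in $(-1,0]$). Thus
$$\cE'=\cO({\textstyle\sum}r_iD_i)\,\sigma^{\lambda-\rho},\quad\text{ where }r=r^*(\lambda)\ \ (\text{resp., }r=r^!(\lambda)).$$
The associated graded module is the quotient of $S(T_Z)\otimes\cE'$ by the symbols of logarithmic vector fields.
A local basis of these fields gives a regular sequence, so this quotient is resolved by
$\bigwedge^{-\bullet}T_Z(-\log D)\otimes S(T_Z)\otimes\cE'$.

The modules $j_*\cE_\lambda$ and $j_!\cE_\lambda$ are the direct images of these extensions under the projective morphism $\pi$.
This filtered direct image is strict~\cite{Sa1}, \cite{Sa2}. Its associated graded is obtained by applying the functor
$$R\pi_*\bigl(\omega_{Z/X}\otimes\pi^*S(T_X)\otimes^L_{S(T_Z)}-\bigr)$$
to the associated graded on $Z$~\cite{La}. So it equals $R\pi_*(\cK\otimes\cE')$. All these identifications are natural, hence $B$-equivariant.
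Taking global sections, we get the isomorphisms.

In degree zero we obtain $F_0j_*\cE_\lambda=\pi_*(\omega_{Z/X}\otimes\cE')$. One has $\omega_X=\cO(-2\rho)$ and
$\omega_Z\cong\cO(-D)\otimes\pi^*\cO(-\rho)$, see~\cite{BrK}, Section~2.2. Therefore
$$\omega_{Z/X}\otimes\cE'\cong\cO\bigl({\textstyle\sum}\lfloor m_i(\lambda)\rfloor D_i\bigr).$$
This line bundle has a non-zero section, since $m_i(\lambda)\geq0$.
\end{proof}

\subsubsection{}\label{infty}
On the affine variety $X_w$ the complex $\cK$ resolves $\det\cN\otimes S(\cN)$. Cohomology commutes with direct limits, so
$$\varinjlim_r\Gamma_r=\Gamma_\infty:=\Gamma\bigl(X_w,\det\cN\otimes S(\cN)\bigr).$$
The weight spaces of $\Gamma_\infty$ are finite-dimensional. The module $\Gamma_\infty$ is also the associated graded of
$\Gamma(j_*\cE_\lambda)$ for the filtration by normal order along $X_w$. Hence $\Gamma_{r^*(\lambda)}$ and $\Gamma_\infty$ have the
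same $H$-character for every dominant $\lambda$.

By Shapiro's lemma,
$$H^\bullet(\fn,\Gamma_\infty)=H^\bullet\bigl(\fn_w,\det\cN_{x_w}\otimes S(\cN_{x_w})\bigr).$$
Consequently, every $H$-weight of $H^\bullet(\fn,\Gamma_\infty)$ has the form
\begin{equation}\label{cone}
w\rho-\rho-\beta\quad\text{ with }\ \beta\in\mathbb Z_{\geq0}\Phi .
\end{equation}

\subsection{}
\begin{stm}{Proposition}{vanish}
Let $\lambda$ be real and dominant, and let $M$ be the module of global sections of $j_!\cE_\lambda$, $\cL_w(\lambda)$ or $j_*\cE_\lambda$. Then
\begin{align}
H^\bullet(\fn,\gr M)_\mu&=0&&\text{if }\ \|\mu+\rho\|<\|\lambda\|,\label{vanA}\\
\Tor_\bullet^{S(\fn^-)}(\mathbb C,\gr M)_\mu&=0&&\text{if }\ \|\mu+\rho\|>\|\lambda\|.\label{vanB}
\end{align}
\end{stm}
\begin{proof}
We use induction on $\dim X_w$, for all $\lambda$ simultaneously. Recall that $\gr\Gamma$ is exact. By the induction hypothesis and the
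long exact sequences, the groups in~(\ref{vanA}) and~(\ref{vanB}) are the same for the three modules, in the stated ranges of $\mu$.
So it is enough to treat $j_*\cE_\lambda$.

Fix $\beta$ in the root lattice and take $\mu=w\lambda-\rho-\beta$. Then
$$c(\lambda):=\|\lambda\|^2-\|\mu+\rho\|^2=2(w\lambda,\beta)-\|\beta\|^2 .$$
Let $A(r)$ and $T(r)$ be the components of $H$-weight $w\rho-\rho-\beta$ in $H^\bullet(\fn,\Gamma_r)$ and in
$\Tor_\bullet^{S(\fn^-)}(\mathbb C,\Gamma_r)$. By Lemma~\ref{semi}, we have to show that $A(r^*(\lambda))=0$ if $c(\lambda)>0$,
and that $T(r^*(\lambda))=0$ if $c(\lambda)<0$. The first paragraph gives, for every dominant $\lambda'$,
\begin{equation}\label{wall}
\begin{aligned}
A(r^!(\lambda'))&\cong A(r^*(\lambda'))&&\text{if }\ c(\lambda')>0,\\
T(r^!(\lambda'))&\cong T(r^*(\lambda'))&&\text{if }\ c(\lambda')<0 .
\end{aligned}
\end{equation}

Replacing $\lambda$ by $\lambda+\varepsilon\rho$ with small $\varepsilon>0$ changes neither $r^*(\lambda)$ nor the sign of $c(\lambda)\neq0$.
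So we may assume that $\lambda$ is regular. Then $t\mapsto r^*(t\lambda)$ is a right-continuous step function on $[0,\infty)$ with a
discrete set of jumps. Its left limit at $t>0$ is $r^!(t\lambda)$, and all its coordinates tend to infinity with $t$.

\smallskip
{\em Case $c(\lambda)<0$.} Here $\beta\neq0$ and $c(t\lambda)<0$ for all $t\in[0,1]$. By~(\ref{wall}),
$T(r^*(\lambda))\cong T(r^*(0))$. So it suffices to prove~(\ref{vanB}) for $\lambda=0$ and all the modules $\Gamma(\cL_y(0))$.

If $X_y$ is the point, then $\Gamma(\cL_y(0))$ is the irreducible Verma module of highest weight $-\rho$ with its PBW filtration.
Its associated graded is free over $S(\fn^-)$ on a generator of weight $-\rho$, so~(\ref{vanB}) holds.
This is the only irreducible module in $\cO$ with this infinitesimal character. Hence $\Gamma(\cL_y(0))=0$ for all other $y$.

\smallskip
{\em Case $c(\lambda)>0$.} Here $(w\lambda,\beta)>0$ and $c(t\lambda)>0$ for all $t\geq1$. By~(\ref{wall}),
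$A(r^*(\lambda))\cong A(r^*(t\lambda))$ for all $t\geq1$. The complex computing this group involves a finite set of weights, independent of $t$.
By~\ref{infty}, for $t\gg0$ the map $\Gamma_{r^*(t\lambda)}\to\Gamma_\infty$ is surjective in these weights.
It is then bijective in these weights, since the characters agree. Therefore $A(r^*(\lambda))$ is the component of weight $w\rho-\rho-\beta$ of
$H^\bullet(\fn,\Gamma_\infty)$. It vanishes by~(\ref{cone}) and~(\ref{Phi}), because $(w\lambda,\beta)>0$.
\end{proof}

\subsection{End of the proof}
Let $L:=\Gamma(\cL_w(\lambda))\neq0$. Consider a non-zero $\fn$-invariant vector of weight $w\lambda-\rho-\beta$ in $\Gamma(j_*\cE_\lambda)$.
The Casimir operator gives $2(w\lambda,\beta)=\|\beta\|^2$. The symbol of this vector in $\Gamma_\infty$ is $\fn$-invariant,
so $(w\lambda,\beta)\leq0$ by~(\ref{cone}) and~(\ref{Phi}). Hence $\beta=0$.

Thus every non-zero $\fb$-stable subspace of $\Gamma(j_*\cE_\lambda)$ contains the line of weight $\Lambda:=w\lambda-\rho$.
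This applies to $L$ and, by Lemma~\ref{semi}, to $F_0\Gamma(j_*\cE_\lambda)$. So $L$ has highest weight $\Lambda$, and
by strictness its highest weight vector lies in $F_0L$. Also $F_{-1}L=0$.

One has $q(\Lambda)=\frac12\|\lambda\|^2$. By Proposition~\ref{vanish} in degree zero and by~\ref{grform}, the Hodge filtration
satisfies~(\ref{max}) and~(\ref{min}). By Theorem~\ref{thmB}, the Shapovalov form is polarized.
The integral of the polarization is invariant and is positive on the highest weight vector, so it is a positive multiple of the Shapovalov form.
This proves Theorem~\ref{thmA}~(i) and the first assertion of Corollary~\ref{corD}. \qed

\section{Proof of Theorem~\ref{thmA} (ii)}\label{secHC}

Now the real group is $G$ itself. Its complexification is $G\times G$, with flag variety $X\times X$ and compact form $U\times U$,
and $K$ is the diagonal copy of $G$. Let $\cM$ be an irreducible $K$-equivariant $\cD_{\lambda'}\boxtimes\cD_\lambda$-module,
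where $\lambda',\lambda$ are real and dominant, and let $V=\Gamma(\cM)\neq0$.

\subsection{The $K$-types}
Let $w_0$ be the longest element of the Weyl group. The point $x:=x_{w_0}$ has stabilizer $B$, so $X\times X=G\times_B(\{x\}\times X)$.
The module $\cM$ is the intermediate extension of a twisted local system of rank one on an orbit $G\times_BX_w$.
Under the open embedding
$$N^-\times X\to X\times X,\qquad (n,y)\mapsto(nx,ny),$$
it becomes $\cO_{N^-}\boxtimes\cL_w(\lambda)$. Hence $F_p\cM$ is the $G$-equivariant sheaf whose restriction to $\{x\}\times X$ is $F_p\cL_w(\lambda)$.

Set $L:=\Gamma(\cL_w(\lambda))$, and let $\ev:V\to L$ be the restriction of sections. For $\xi\in\fg$ and $b\in\fb$ one has
\begin{equation}\label{ev}
\ev((0,\xi)v)=\xi\ev(v),\qquad \ev((b,0)v)=-\mu(b)\ev(v),
\end{equation}
where $\mu:=-w_0(\lambda'-\rho)$. So, as a $K$-module, $F_pV$ is algebraically induced from the $B$-module $F_pL\otimes\mathbb C_{-\mu}$.
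Let $E$ be an irreducible finite-dimensional $G$-module. By Frobenius reciprocity, the map $\phi\mapsto\ev\circ\phi$ gives isomorphisms
\begin{equation}\label{types}
\Hom_K(E^*,F_pV)\cong(F_pL\otimes E)^{\fn}_\mu .
\end{equation}
This completes the proof of Corollary~\ref{corD}.

Equip $E$ with a positive definite invariant form. The filtration $F_pL\otimes E$ of $L\otimes E$ is admissible, and the product form
is polarized by Theorem~\ref{thmA}~(i). The weight $\mu+\rho=-w_0\lambda'$ is dominant. Hence for any non-zero sum $\beta$ of positive roots
$$q(\mu+\beta)-q(\mu)=(\mu+\rho,\beta)+\tfrac12\|\beta\|^2>0 .$$
By Theorem~\ref{thmC}, the space $(L\otimes E)^{\fn}_\mu$ is polarized.

\subsection{The form}
Using the normalized Haar measure on $U\subset K$, define
$$h(v,v'):=\int_U\langle\ev(kv),\ev(kv')\rangle\,dk\qquad\text{ for }v,v'\in V .$$
This Hermitian form is invariant under $U\subset K$, so distinct $K$-isotypic components are orthogonal.
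For $\xi\in\fu$, formula~(\ref{ev}) gives $\ev(k(0,\xi)v)=(\operatorname{Ad}k\,\xi)\ev(kv)$, and $\operatorname{Ad}k\,\xi\in\fu$ is
skew-adjoint on $L$. Thus $h$ is invariant under the diagonal copy of $\fu$ and under $0\oplus\fu$, hence under $\fu\oplus\fu$.

For $\phi,\phi'\in\Hom_K(E^*,V)$ and $\eta,\eta'\in E^*$, Schur orthogonality gives
$$h(\phi(\eta),\phi'(\eta'))=\frac{\langle\eta,\eta'\rangle_{E^*}}{\dim E}\,
\langle\ev\circ\phi,\ev\circ\phi'\rangle_{L\otimes E}.$$
Together with~(\ref{types}), this shows that $(V,F,h)$ is an orthogonal sum of the spaces $E^*\otimes(L\otimes E)^{\fn}_\mu$,
in which the first factor is positive definite and the second is polarized. So $h$ is polarized.

Since $V$ is an irreducible Harish-Chandra module, the integral of the polarization is a real multiple of $h$.
Both forms are positive definite on $F_0V$. This space is non-zero, because it contains the lowest $K$-types~\cite{DV1}.
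Hence the multiple is positive. \qed

\end{document}
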